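\documentclass[10pt]{amsart}
\usepackage[hmargin=35mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\se}{\subseteq}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{prob}[prop]{Problem}
\newtheorem{imain}{Theorem}
\renewcommand{\theimain}{\Alph{imain}}
\newtheorem{iprop}[imain]{Proposition}
\theoremstyle{definition}
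\newtheorem{exam}[prop]{Example}

\title[Convex sets modelled on a symmetric space]{Convex sets modelled on\\ a symmetric space of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an irreducible symmetric space of non-compact type and of rank at least two. We prove a Karpelevich--Mostow theorem in which no group acts: inside a non-positively curved symmetric space of finite or infinite dimension, every closed convex set roughly similar to $X$ is at bounded distance from a totally geodesic copy of $X$. In rank one this fails, as the exotic spaces of Monod and Py show.

The mechanism is a spectral gap for the Tits building of $X$. We establish this gap, with its sharp constant, for maps into arbitrary CAT(0) spaces.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}
A map $\varphi\colon X\to Y$ between metric spaces is a \emph{roughly similar embedding} if there are $t>0$ and $D\geq 0$ such that
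\[
\big|d(\varphi(x),\varphi(y))-t\,d(x,y)\big|\leq D\qquad(\forall\,x,y\in X).
\]
If moreover $\varphi(X)$ has finite Hausdorff distance from $Y$, we say that $Y$ is \emph{roughly similar} to $X$. By a \emph{Hadamard manifold} we mean a complete, simply connected Riemannian manifold of non-positive curvature, modelled on a Hilbert space of finite or infinite dimension. It is \emph{symmetric} if its geodesic symmetries are isometries.

Throughout the article, $X$ is an irreducible symmetric space of non-compact type, of finite dimension and of rank $r\geq 2$.

\begin{imain}\label{thm:A}
Let $Y$ be a closed convex subset of a symmetric Hadamard manifold. If $Y$ is roughly similar to $X$, then $Y$ contains a totally geodesic submanifold which is homothetic to $X$ and has finite Hausdorff distance from $Y$.
\end{imain}

No group is assumed to act on $Y$. The set $Y$ need not be locally compact, and the rank of the ambient manifold is arbitrary. The theorem applies to all finite-dimensional symmetric spaces of non-positive curvature, to the spaces $X(p,\infty)$ associated with $\mathrm{O}(p,\infty)$, and to the infinite rank spaces of~\cite{Du1}.

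\medskip
The proof rests on an inequality for maps defined on the Tits building of $X$: such a map cannot shorten the edges of the building without being off-centre. For Theorem~\ref{thm:A} we need this inequality for Hilbert spaces, together with its equality case. It turns out to hold with the same constant for \emph{every} CAT(0) target, and this is our second main result (Theorem~\ref{thm:B}).

\subsection{Context}
By a theorem of Karpelevich and Mostow~\cite{Ka,Mo}, a simple Lie group acting non-trivially on a finite-dimensional symmetric space of non-compact type has a totally geodesic orbit. Monod and Py~\cite{MP} showed that the infinite-dimensional hyperbolic space $\HH^\infty$ behaves differently. For $0<t<1$, they construct convex subsets $C_t\se\HH^\infty$ on which $\mathrm{Isom}(\HH^n)$ acts minimally and cocompactly. Each $C_t$ is roughly similar to $\HH^n$, and none contains a totally geodesic copy of $\HH^n$ at finite Hausdorff distance. See~\cite{DS} for the many further actions on $\HH^\infty$.

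If no group is required, rank one is flexible already in finite dimension. Indeed, by a theorem of Bonk and Schramm~\cite{BS}, every rank one symmetric space and every tree of bounded valency is roughly similar to a convex subset of some $\HH^N$.

In higher rank, the rigidity theorems closest to Theorem~\ref{thm:A} use one of three additional hypotheses.
\begin{itemize}
\item \emph{Geodesic completeness.} Leeb~\cite{Le} recognises higher rank symmetric spaces and Euclidean buildings from their Tits boundary, among locally compact, geodesically complete CAT(0) spaces. See also~\cite{CM}.
\item \emph{Equality of ranks.} Kleiner and Leeb~\cite{KL2} classify the closed top-dimensional subbuildings in the boundary of a finite-dimensional symmetric space. They deduce the rigidity of convex sets invariant under Zariski-dense groups; compare~\cite{Q}.
\item \emph{A lattice.} Harmonic maps yield totally geodesic orbits for higher rank lattices~\cite{MSY}, also in infinite-dimensional symmetric spaces of finite rank~\cite{Du2}.
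\end{itemize}
None of these is available in the setting of Theorem~\ref{thm:A}.

\medskip
Spectral gaps with respect to CAT(0) targets were introduced by Wang~\cite{Wa} in order to extend Garland's method, and were studied by Izeki--Nayatani~\cite{IN} and by Pansu~\cite{Pa}. For cycles, the sharp bound is Gromov's Wirtinger inequality~\cite{Gr}. For thick spherical buildings, the natural guess is that the best CAT(0) target is the cone over the building itself. For finite projective planes this question is discussed in~\cite{Pa} and, as far as we know, it is open. We confirm the guess for the buildings of real simple Lie groups.

\subsection{Results}
Let $G$ be the identity component of the isometry group of $X$, and let $K$ be the stabiliser of a point $x$. Write $\fg=\fk\oplus\fp$ and identify $\fp$ with $T_xX$. Fix a maximal abelian subspace $\fa\se\fp$ and a closed Weyl chamber in $\fa$. The unit vectors $\omega_1,\dots,\omega_r$ spanning the edges of this chamber are called its \emph{vertices}. The stabiliser in $K$ of $v\in\fp$ is denoted by $K_v$, and $dk$ is the Haar probability measure of $K$.

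Let $v,w$ be two distinct vertices. Then $K/K_v$ and $K/K_w$ are the sets of vertices of two given types in the Tits building of $X$, and $(kK_v,kK_w)$ ranges over the edges joining them.

\begin{imain}\label{thm:B}
Let $Y$ be any complete CAT(0) space and let $F_1\colon K/K_v\to Y$ and $F_2\colon K/K_w\to Y$ be square-integrable maps. Then
\[
\int_K d\big(F_1(k),F_2(k)\big)^2dk\ \geq\ \big(1-\la v,w\ra\big)\,\min_{y\in Y}\int_K\Big(d(F_1(k),y)^2+d(F_2(k),y)^2\Big)dk .
\]
\end{imain}

The constant is optimal, since equality holds for $Y=\fp$ with $F_1(k)=kv$ and $F_2(k)=kw$. When $r=2$, the building is a generalised $m$-gon and the constant is $1-\cos(\pi/m)$. Thus the real, complex, quaternionic and octonionic projective planes have spectral gap exactly $1/2$ with respect to the class of all CAT(0) spaces.

\medskip
We now allow $Y$ to be any complete CAT(0) space roughly similar to $X$. After rescaling $X$, we can and do assume $t=1$. The map $\varphi$ then induces a boundary map $\Xi\colon\partial X\to\partial Y$ (Lemma~\ref{lem:boundary}). For a unit vector $u\in T_xX$, we write $\Xi(u)$ for the image of the endpoint of the ray tangent to $u$.

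Call $Y$ \emph{Hilbertian} if each of its tangent cones is isometric to a closed convex cone in a Hilbert space. Closed convex subsets of Hadamard manifolds are Hilbertian. A \emph{slab} is a subset isometric to $\R^r\times[0,\epsilon]$ for some $\epsilon>0$.

\begin{imain}\label{thm:C}
Let $Y$ be a complete CAT(0) space roughly similar to $X$, with $t=1$. There is a constant $D'$ such that the following hold.
\begin{enumerate}
\item For each $x\in X$ and each pair of distinct vertices $v,w$, there is a point $o$ within distance $D'$ of $\varphi(x)$ such that, for all $k\in K$, the rays from $o$ to $\Xi(kv)$ and $\Xi(kw)$ bound a flat sector of angle $\angle(v,w)$.
\item Suppose that $Y$ is Hilbertian. For each $x\in X$ there is a point $o$ within distance $D'$ of $\varphi(x)$ such that, for every maximal flat $A$ through $x$, the sphere $\Xi(\partial A)$ bounds a flat through $o$.
\item Suppose that $Y$ is Hilbertian and contains no slab. Then $\varphi$ is within distance $D'$ of an isometric embedding $X\to Y$.
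\end{enumerate}
\end{imain}

Point~(2) is precisely what fails for the spaces $C_t$ of~\cite{MP}. Point~(3) applies, for instance, to the convex subsets of a finite-dimensional real-analytic Hadamard manifold without $(r+1)$-flats.

Trees admit roughly similar embeddings in $\HH^\infty$; see~\cite[\S5.1]{MP}. The linear part of our argument shows that this, too, is special to rank one.

\begin{iprop}\label{prop:D}
Let $\mathbf{k}$ be a non-Archimedean local field and let $n\geq3$. The Bruhat--Tits building of $\SL_n(\mathbf{k})$ admits no roughly similar embedding in a complete Hilbertian CAT(0) space. In particular, it admits none in a Hadamard manifold of any dimension.
\end{iprop}

One would like the conclusion of Theorem~\ref{thm:A} for every complete CAT(0) space roughly similar to $X$. We fall short of this. In that generality we only prove Theorem~\ref{thm:C}(1), because we can analyse equality in Theorem~\ref{thm:B} only for Hilbert targets.

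\medskip
Section~\ref{sec:gap} contains the proof of Theorem~\ref{thm:B}, and Section~\ref{sec:equality} treats the equality case in Hilbert spaces. In Section~\ref{sec:convex} we apply these results to the tangent cone at a barycentre of the boundary map, and obtain Theorems~\ref{thm:C} and~\ref{thm:A}. Section~\ref{sec:further} proves Proposition~\ref{prop:D} and discusses the hypotheses.

\section{The spectral gap}\label{sec:gap}

We shall view the pair $(F_1,F_2)$ as two points in a CAT(0) space on which $K$ acts, and then smooth these points along their $K$-orbits. The smoothing reduces the variance at a rate given by the Dirichlet energy of the orbits. It reduces the distance between the two points at least $1-\la v,w\ra$ times as fast, because they are fixed by different root subgroups. The first rate is exact only in a cone, so we pass to a tangent cone before each step.

\subsection{Conventions}
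We refer to~\cite{BH} and~\cite{St} for the following facts about a complete CAT(0) space $Z$. If $(y_s)_{0\leq s\leq1}$ is a geodesic, then
\begin{equation}\label{eq:CN}
d(y_s,z)^2\leq(1-s)\,d(y_0,z)^2+s\,d(y_1,z)^2-s(1-s)\,d(y_0,y_1)^2 .
\end{equation}
Any four points satisfy
\begin{equation}\label{eq:quad}
d(y,z')^2+d(y',z)^2\leq d(y,z)^2+d(y',z')^2+d(y,y')^2+d(z,z')^2 .
\end{equation}
A lower semi-continuous convex function with bounded sublevel sets attains its minimum. Probability measures of bounded support have barycentres, and the barycentre is $1$-Lipschitz for the Wasserstein distance $W_1$.

The tangent cone $T_oZ$ is always taken to be complete; it is a CAT(0) Euclidean cone. In any such cone, $|\nu|$ denotes the distance to the apex, and $\la\nu,\nu'\ra$ is defined by
\[
d(\nu,\nu')^2=|\nu|^2+|\nu'|^2-2\la\nu,\nu'\ra .
\]
The function $\la\cdot,\nu\ra$ is positively homogeneous and $|\nu|$-Lipschitz. The map $\log_o\colon Z\to T_oZ$ is $1$-Lipschitz and satisfies $|\log_oz|=d(o,z)$. The positive multiples of its values are dense in $T_oZ$. Finally, the derivative at $o$ of $d(\cdot,z)^2$ along the geodesic $[0,1]\to[o,y]$ is $-2\la\log_oz,\log_oy\ra$.

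\medskip
Let $\Sigma^+$ be the set of positive restricted roots and let $W$ be the Weyl group. For the inner product given by the opposite of the Killing form of $\fg$, there is an orthogonal decomposition
\[
\fk=\fm\oplus\bigoplus_{\beta\in\Sigma^+}\fk_\beta,\qquad\fk_\beta=\fk\cap(\fg_\beta+\fg_{-\beta}),
\]
where $\fm$ is the centraliser of $\fa$ in $\fk$. We fix an orthonormal basis $(U_j)$ of $\fk$ adapted to this decomposition.

For a vertex $v$, set $\Sigma_v=\{\beta\in\Sigma^+:\beta(v)>0\}$. The Lie algebra of $K_v$ is the sum of $\fm$ and of the $\fk_\beta$ with $\beta\notin\Sigma_v$. The stabiliser $W_v$ of $v$ in $W$ permutes $\Sigma_v$, and its fixed space in $\fa$ is $\R v$. Any two vertices have non-negative inner product.

\subsection{The energy of an orbit}
Let $K$ act by isometries on a complete CAT(0) space $Z$; we do not assume that the action is continuous. For $U\in\fk$ and $z\in Z$, define
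\[
|Uz|=\sup_{s\neq0}\frac{d(e^{sU}z,z)}{|s|}\in[0,\infty],\qquad E(z)=\sum_j|U_jz|^2 .
\]
Both are lower semi-continuous convex functions of $z$. Call $z$ a \emph{Lipschitz point} if $k\mapsto kz$ is Lipschitz. Using the local coordinates $e^{s_1U_1}e^{s_2U_2}\cdots$ on $K$, one sees that this is equivalent to $E(z)<\infty$.

The next lemma is an instance of the parallelogram law of Korevaar and Schoen~\cite{KS}.

\begin{lemma}\label{lem:quadratic}
If $z$ is a Lipschitz point, then $U\mapsto|Uz|^2$ is a quadratic form on $\fk$. Consequently, $E$ is $K$-invariant and $d(kz,z)\leq\mathrm{diam}(K)\sqrt{E(z)}$ for all $k\in K$.
\end{lemma}

\begin{proof}
By subadditivity, $d(e^{sU}z,z)/|s|$ converges to $|Uz|$ as $s\to0$. Since $z$ is a Lipschitz point, this limit is unchanged if $sU$ is replaced by $sU+O(s^2)$. Thus $U\mapsto|Uz|$ is a seminorm. Apply~\eqref{eq:quad} to the quadrilateral with consecutive corners $z$, $e^{sU}z$, $e^{sU}e^{sU'}z$, $e^{sU'}z$, and let $s\to0$. This gives
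\[
|(U+U')z|^2+|(U-U')z|^2\leq2|Uz|^2+2|U'z|^2 .
\]
The same inequality for the pair $U+U'$, $U-U'$ is the reverse one. Hence the seminorm satisfies the parallelogram law, and $E(z)$ is the trace of the resulting quadratic form.

The last two assertions follow from $|U(kz)|=|(\Ad(k^{-1})U)z|$ and from $|Uz|\leq|U|\sqrt{E(z)}$.
\end{proof}

Until the end of this section, $v$ and $w$ are distinct vertices and $c=\la v,w\ra\in[0,1)$. We write
\[
E_\beta(z)=\sum_{U_j\in\fk_\beta}|U_jz|^2 .
\]

\begin{lemma}\label{lem:roots}
Let $z_1,z_2$ be Lipschitz points fixed by $K_v$ and $K_w$ respectively. Then
\begin{equation}\label{eq:average}
\sum_{\beta\in\Sigma_v}\frac{\beta(w)}{\beta(v)}\,E_\beta(z_1)=c\,E(z_1),
\end{equation}
and
\begin{equation}\label{eq:roots}
\sum_j\big(|U_jz_1|-|U_jz_2|\big)^2\ \geq\ (1-c)\big(E(z_1)+E(z_2)\big).
\end{equation}
\end{lemma}

\begin{proof}
Every $s\in W_v$ is represented by an element of $K_v$, and this element maps $\fk_\beta$ isometrically onto $\fk_{s\beta}$. By Lemma~\ref{lem:quadratic}, we have $E_{s\beta}(z_1)=E_\beta(z_1)$ for $\beta\in\Sigma_v$. Therefore the left-hand side of~\eqref{eq:average} is unchanged if $w$ is replaced by $sw$. We may thus replace $w$ by its average over $W_v$, which is $cv$. Since $E(z_1)=\sum_{\beta\in\Sigma_v}E_\beta(z_1)$, this proves~\eqref{eq:average}.

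The product $|U_jz_1|\,|U_jz_2|$ vanishes unless $U_j\in\fk_\beta$ for some $\beta\in\Sigma_v\cap\Sigma_w$. In that case,
\begin{equation}\label{eq:amgm}
2|U_jz_1|\,|U_jz_2|\leq\frac{\beta(w)}{\beta(v)}|U_jz_1|^2+\frac{\beta(v)}{\beta(w)}|U_jz_2|^2 .
\end{equation}
Sum over $j$, and use~\eqref{eq:average} and its analogue for $z_2$. We obtain
\[
2\sum_j|U_jz_1|\,|U_jz_2|\leq c\big(E(z_1)+E(z_2)\big),
\]
which is~\eqref{eq:roots}.
\end{proof}

\subsection{A monotone quantity}
A \emph{configuration} $\mathbf z$ consists of a complete CAT(0) space $Z$ with an isometric $K$-action, together with two Lipschitz points $z_1,z_2$ fixed by $K_v$ and $K_w$ respectively. We associate with it the three numbers
\begin{gather*}
\cD(\mathbf z)=d(z_1,z_2)^2,\qquad\cE(\mathbf z)=E(z_1)+E(z_2),\\
\cV(\mathbf z)=\min_{o\in Z^K}\big(d(z_1,o)^2+d(z_2,o)^2\big).
\end{gather*}
The set $Z^K$ is non-empty because it contains the barycentre of the orbit $Kz_1$.

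We call $\mathbf z$ \emph{centred} if $Z$ is a Euclidean cone, $K$ fixes its apex, and
\[
\la z_1,\nu\ra+\la z_2,\nu\ra\leq0\qquad(\forall\,\nu\in Z^K).
\]
In that case $\cV(\mathbf z)=|z_1|^2+|z_2|^2$.

\begin{lemma}\label{lem:centre}
For every configuration $\mathbf z$ there is a centred configuration $\mathbf z'$ with
\[
\cD(\mathbf z')\leq\cD(\mathbf z),\qquad\cE(\mathbf z')\leq\cE(\mathbf z),\qquad\cV(\mathbf z')=\cV(\mathbf z).
\]
\end{lemma}

\begin{proof}
Let $o$ be the unique minimiser on $Z$ of the function
\[
y\longmapsto\int_K\big(d(kz_1,y)^2+d(kz_2,y)^2\big)dk .
\]
It is fixed by $K$, and hence it realises the minimum defining $\cV(\mathbf z)$. The group $K$ acts on $T_oZ$, and we set $z_i'=\log_oz_i$. Since $\log_o$ is equivariant and $1$-Lipschitz, this defines a configuration satisfying the two inequalities.

By the first variation formula,
\[
\int_K\big(\la kz_1',\nu\ra+\la kz_2',\nu\ra\big)dk\leq0
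\]
for $\nu=\log_oy$, hence for all $\nu\in T_oZ$. Taking $\nu$ fixed by $K$, we see that $\mathbf z'$ is centred. Therefore $\cV(\mathbf z')=|z_1'|^2+|z_2'|^2=\cV(\mathbf z)$.
\end{proof}

For $\tau>0$, define
\[
\Phi_\tau=\cD-(1-c)\,\cV+(1-c)\,\tau\,\cE .
\]
Our smoothing operation is the resolvent of $E$, familiar from the theory of gradient flows on CAT(0) spaces~\cite{Ma}.

\begin{prop}\label{prop:step}
Let $\mathbf z$ be a centred configuration, and let $y_i$ minimise $\tau E+d(\cdot,z_i)^2$. Then $y_1,y_2$ form a configuration $\mathbf y$, and
\[
\Phi_\tau(\mathbf y)\leq\Phi_\tau(\mathbf z),\qquad\cD(\mathbf y)\leq\cD(\mathbf z),\qquad\cV(\mathbf y)\leq\cV(\mathbf z)-2\tau\,\cE(\mathbf y).
\]
\end{prop}

\begin{proof}
The minimiser $y_i$ is unique and has finite energy. As $E$ is $K$-invariant, $y_i$ is fixed by the stabiliser of $z_i$. So $\mathbf y$ is a configuration. Write $\delta_i=d(y_i,z_i)$.

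\smallskip\noindent\emph{The distance.} Set $a_j=|U_jy_1|$ and $b_j=|U_jy_2|$. At time $s$ on the geodesic from $y_1$ to $y_2$, the energy is at most $\sum_j((1-s)a_j+sb_j)^2$. The minimality of $y_1$ and~\eqref{eq:CN} give, as $s\to0$,
\[
0\leq2\tau\sum_ja_j(b_j-a_j)+d(y_2,z_1)^2-\delta_1^2-\cD(\mathbf y).
\]
Add to this the inequality obtained by exchanging the indices $1$ and $2$. By~\eqref{eq:quad},
\[
d(y_2,z_1)^2+d(y_1,z_2)^2-\delta_1^2-\delta_2^2\leq\cD(\mathbf y)+\cD(\mathbf z).
\]
Hence $\cD(\mathbf y)+2\tau\sum_j(a_j-b_j)^2\leq\cD(\mathbf z)$, and~\eqref{eq:roots} yields
\begin{equation}\label{eq:D}
\cD(\mathbf y)\leq\cD(\mathbf z)-2\tau(1-c)\,\cE(\mathbf y).
\end{equation}

\smallskip\noindent\emph{The variance.} On the cone $Z$ we have $E(\lambda y)=\lambda^2E(y)$. Comparing $y_i$ with its multiples $\lambda y_i$, we find $\tau E(y_i)+|y_i|^2=\la y_i,z_i\ra$. Equivalently,
\begin{equation}\label{eq:norm}
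|y_i|^2=|z_i|^2-2\tau E(y_i)-\delta_i^2 .
\end{equation}
The apex is fixed by $K$, so this proves the asserted upper bound on $\cV(\mathbf y)$.

For a lower bound, let $\nu\in Z^K$. Since $\mathbf z$ is centred, we have $\la y_1,\nu\ra+\la y_2,\nu\ra\leq(\delta_1+\delta_2)|\nu|$. Thus
\begin{align*}
d(y_1,\nu)^2+d(y_2,\nu)^2&\geq|y_1|^2+|y_2|^2+2|\nu|^2-2(\delta_1+\delta_2)|\nu|\\
&\geq|y_1|^2+|y_2|^2-\delta_1^2-\delta_2^2 .
\end{align*}
On the other hand, \eqref{eq:CN} shows that the value of $\tau E+d(\cdot,z_i)^2$ at $z_i$ exceeds its minimum by at least $\delta_i^2$. This means that $2\delta_i^2\leq\tau(E(z_i)-E(y_i))$. Combining these estimates with~\eqref{eq:norm}, we get
\begin{equation}\label{eq:V}
\cV(\mathbf y)\geq\cV(\mathbf z)-2\tau\,\cE(\mathbf y)-\tau\big(\cE(\mathbf z)-\cE(\mathbf y)\big).
\end{equation}
Subtracting $1-c$ times~\eqref{eq:V} from~\eqref{eq:D} gives $\Phi_\tau(\mathbf y)\leq\Phi_\tau(\mathbf z)$.
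\end{proof}

\begin{prop}\label{prop:config}
Every configuration satisfies $\cD\geq(1-c)\,\cV$.
\end{prop}

\begin{proof}
Fix $\tau>0$. Starting from a configuration $\mathbf z^0$, we obtain $\mathbf z^{n+1}$ from $\mathbf z^n$ by applying Lemma~\ref{lem:centre} and then Proposition~\ref{prop:step}. Along this sequence, $\Phi_\tau$ and $\cD$ do not increase. Moreover,
\[
2\tau\sum_{n\geq1}\cE(\mathbf z^n)\leq\cV(\mathbf z^0),
\]
so that $\cE(\mathbf z^n)\to0$. By Lemma~\ref{lem:quadratic}, the diameter $\epsilon_n$ of the orbit of $z_1^n$ tends to zero. The barycentre of this orbit is fixed by $K$, whence
\[
\cV(\mathbf z^n)\leq\epsilon_n^2+\big(\sqrt{\cD(\mathbf z^n)}+\epsilon_n\big)^2=\cD(\mathbf z^n)+o(1).
\]
Since $c\geq0$, it follows that $\Phi_\tau(\mathbf z^0)\geq\liminf_n\Phi_\tau(\mathbf z^n)\geq0$. Now let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
As usual, square-integrable maps are measurable and have separable range. The space $Z=L^2(K,Y)$ is a complete CAT(0) space~\cite{KS}, and $K$ acts continuously on it by right translations. The $K$-fixed points are the constant maps. The maps $F_1,F_2$ are points of $Z$ fixed by $K_v$ and $K_w$, and the theorem asserts that $\cD\geq(1-c)\cV$ for this pair. Both sides depend continuously on the pair. By Proposition~\ref{prop:config}, it therefore suffices to approximate any $z\in Z$ by Lipschitz points that are fixed by the stabiliser of $z$.

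Let $\rho$ be a smooth, conjugation-invariant probability density on $K$. Let $z_\rho$ be the barycentre of the image of $\rho(k)\,dk$ under $k\mapsto kz$. If $h$ fixes $z$, then $hkz=hkh^{-1}z$, so $h$ preserves this measure and fixes $z_\rho$. For arbitrary $h\in K$, we have
\[
d(hz_\rho,z_\rho)\leq\mathrm{diam}(Kz)\,\|\rho(h^{-1}\cdot)-\rho\|_1 ,
\]
so $z_\rho$ is a Lipschitz point. Finally, $z_\rho\to z$ as the support of $\rho$ shrinks to the identity.
\end{proof}

\section{The equality case in Hilbert spaces}\label{sec:equality}

Write $c_{ij}=\la\omega_i,\omega_j\ra$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, numbered so that $\alpha_i(\omega_j)=0$ for $i\neq j$. The following lemma is where we use that $X$ is irreducible and of higher rank.

\begin{lemma}\label{lem:generate}
Let $\alpha$ be a simple root. The subspaces $\fk_\gamma$, where $\gamma\in\Sigma^+$ is not proportional to $\alpha$, generate the Lie algebra $\fk$.
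\end{lemma}

\begin{proof}
Let $\fq$ be the sum of these subspaces. Let $\mathfrak s$ be the sum of the $\fg_\gamma$ over all roots $\gamma$ not proportional to $\alpha$; it is non-zero since $r\geq2$. Denote by $\mathfrak l$ the centraliser of $\ker\alpha$ in $\fg$. Then $\fg=\mathfrak l\oplus\mathfrak s$ and $[\mathfrak l,\mathfrak s]\se\mathfrak s$. Hence $\mathfrak s$ generates an ideal of $\fg$, which must be $\fg$ because $\fg$ is simple.

In the same way, $\fk=(\mathfrak l\cap\fk)\oplus\fq$, and $\fq$ generates an ideal of $\fk$. Let $U\in\fk$ be orthogonal to this ideal. Then $U$ lies in $\mathfrak l$ and commutes with $\fq$. It therefore commutes with $[\ker\alpha,\fq]=\mathfrak s\cap\fp$, hence with $\mathfrak s$, hence with $\fg$. Thus $U=0$.
\end{proof}

\begin{prop}\label{prop:linear}
Consider a continuous orthogonal representation of $K$ on a real Hilbert space $\mathcal H$ without non-zero invariant vectors. For $1\leq i\leq r$, let $z_i\in\mathcal H$ be fixed by $K_{\omega_i}$. Then
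\begin{equation}\label{eq:linear}
2\la z_i,z_j\ra\leq c_{ij}\big(|z_i|^2+|z_j|^2\big)\qquad(\forall\,i,j).
\end{equation}
If equality holds for all $i,j$, then the linear map $L\colon\fa\to\mathcal H$ defined by $L(\omega_i)=z_i$ is equivariant under the normaliser $N_K(\fa)$.
\end{prop}

\begin{proof}
We can treat each isotypic component separately. We may thus assume that all vectors are smooth and that $-\sum_lU_l^2$ acts as a scalar $\lambda>0$. The number $|Uz|$ is then the norm of the vector $Uz$, and
\[
\lambda\la z_i,z_j\ra=\sum_l\la U_lz_i,U_lz_j\ra .
\]
For $i=j$, the inequality~\eqref{eq:linear} is trivial. For $i\neq j$, it follows from the Cauchy--Schwarz inequality, \eqref{eq:amgm} and~\eqref{eq:average}.

Suppose that equality holds, and let $U\in\fk_\beta$. The equality cases of the inequalities just used show that $Uz_i/\beta(\omega_i)$ is the same vector $e_U$ for all $i$ with $\beta(\omega_i)>0$. For the other indices, $Uz_i=0$. In other words,
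\begin{equation}\label{eq:eU}
U\,L(u)=\beta(u)\,e_U\qquad(u\in\fa,\ \beta\in\Sigma^+,\ U\in\fk_\beta).
\end{equation}

Let $s\in W$ be the reflection associated with a simple root $\alpha$, and let $n\in N_K(\fa)$ represent it. Consider the linear map
\[
J(u)=n\,L(u)-L(su)\qquad(u\in\fa).
\]
It vanishes on $\ker\alpha$, because $\ker\alpha$ is spanned by vertices fixed by $n$.

Let $\gamma\in\Sigma^+$ be non-proportional to $\alpha$, and let $U\in\fk_\gamma$. Then $s\gamma$ is a positive root and $U'=\Ad(n^{-1})U$ belongs to $\fk_{s\gamma}$. By~\eqref{eq:eU},
\[
U\,J(u)=n\,U'L(u)-U\,L(su)=\gamma(su)\,(n\,e_{U'}-e_U).
\]
The left-hand side vanishes on $\ker\alpha$, whereas $\gamma\circ s$ does not. Therefore $n\,e_{U'}=e_U$, and $U\,J(u)=0$ for all $u$. By Lemma~\ref{lem:generate} and the connectedness of $K$, the vector $J(u)$ is $K$-invariant. Hence it is zero.

This proves the equivariance, since $N_K(\fa)$ is generated by the representatives of the simple reflections.
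\end{proof}

\section{Convex sets and their barycentres}\label{sec:convex}

\subsection{The boundary map}
We denote by $b_\xi$ a Busemann function centred at $\xi$. For a point $o$ of a complete CAT(0) space $Y$ and $\eta\in\partial Y$, let $R_o(\eta)\in T_oY$ be the unit vector tangent to the ray from $o$ to $\eta$. The map $R_o$ is continuous for the cone topology, and $\angle_o(\eta,\eta')$ is at most the angular distance $\angle(\eta,\eta')$. The derivative of $b_\eta$ at $o$ along $[0,1]\to[o,z]$ is $-\la R_o(\eta),\log_oz\ra$.

\begin{lemma}\label{lem:boundary}
Let $\varphi\colon S\to Y$ be a roughly similar embedding between complete CAT(0) spaces, with $t=1$ and additive constant $D$. There is a continuous map $\Xi\colon\partial S\to\partial Y$ with the following properties.
\begin{enumerate}
\item It preserves angular distances.
\item For all $\xi\in\partial S$ and $x,y\in S$, the numbers $b_{\Xi(\xi)}(\varphi(y))-b_{\Xi(\xi)}(\varphi(x))$ and $b_\xi(y)-b_\xi(x)$ differ by at most $2D$.
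\item If $\xi,\xi'$ are the endpoints of a geodesic line through $x$, and if the Busemann functions are normalised to vanish at $\varphi(x)$, then $b_{\Xi(\xi)}+b_{\Xi(\xi')}\geq-3D$ on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be the ray from $x$ to $\xi$ and set $p_s=\varphi(\gamma(s))$. Take $s>D$ and $s'\geq s+2D$, and write
\[
a=d(p_0,p_s),\qquad b=d(p_0,p_{s'}),\qquad e=d(p_s,p_{s'}).
\]
Then $a\leq b$ and $e\leq b-a+3D$. The comparison angle $\theta$ at $p_0$ satisfies
\[
4ab\sin^2(\theta/2)=(e-b+a)(e+b-a)\leq6Db .
\]
Thus $p_s$ is within $\sqrt{6Da}$ of the point at distance $a$ from $p_0$ on $[p_0,p_{s'}]$. By convexity of the metric, the segments $[p_0,p_{s'}]$ converge to a ray $c_\xi$, and
\[
d(c_\xi(s),p_s)=O(1+\sqrt s)
\]
with a constant depending only on $D$. Let $\Xi(\xi)$ be the endpoint of $c_\xi$. The last estimate shows that $\Xi(\xi)$ does not depend on $x$ and, by convexity again, that $\Xi$ is continuous. It also gives~(1), since the angular distance is determined by the linear rate of divergence of rays~\cite[II.9.8]{BH}.

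As $p_s$ converges to $\Xi(\xi)$, the functions $d(\cdot,p_s)-d(p_0,p_s)$ converge to a Busemann function of $\Xi(\xi)$; see~\cite[II.8]{BH}. This gives~(2). For~(3), let $p_s'$ be the corresponding points for $\xi'$. Then $d(z,p_s)+d(z,p_s')\geq2s-D$ for every $z$, while $d(p_0,p_s)+d(p_0,p'_s)\leq2s+2D$.
\end{proof}

For the rest of this section, $Y$ is a complete CAT(0) space roughly similar to $X$, with $t=1$. To lighten the notation, we write $b_\xi$ and $R_o(\xi)$ in $Y$ instead of $b_{\Xi(\xi)}$ and $R_o(\Xi(\xi))$. Given $x\in X$, we identify $\partial X$ with the unit sphere of $T_xX=\fp$. Since $\Xi$ preserves angular distances,
\begin{equation}\label{eq:angles}
\la R_o(ku),R_o(ku')\ra\geq\la u,u'\ra
\end{equation}
for all $o\in Y$, all $k\in K$ and all unit vectors $u,u'\in\fa$.

\subsection{Barycentres}
We use the barycentres of Douady--Earle~\cite{DE} and Besson--Courtois--Gallot~\cite{BCG}. For $x\in X$ and a non-empty set $I$ of vertices, consider the convex Lipschitz function
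\[
B^I_x(z)=\sum_{v\in I}\int_K\big(b_{kv}(z)-b_{kv}(\varphi(x))\big)dk\qquad(z\in Y).
\]

\begin{lemma}\label{lem:bary}
The function $B^I_x$ attains its minimum. All its minimisers lie within a distance $D'$ of $\varphi(x)$, where $D'$ is independent of $x$ and $I$. A point $o$ is a minimiser if and only if
\begin{equation}\label{eq:balanced}
\sum_{v\in I}\int_K\la R_o(kv),\nu\ra\,dk\leq0\qquad(\forall\,\nu\in T_oY).
\end{equation}
\end{lemma}

\begin{proof}
Consider first the analogous function on $X$ itself. It is convex and vanishes at $x$. Its gradient at $x$ is a $K$-invariant vector of $\fp$, hence zero. Suppose that it vanishes at another point $\exp_x(u)$. Then all the functions $b_{kv}$ are affine on the segment joining the two points, so $[kv,u]=0$ for all $k$. This is impossible, because $Kv$ spans $\fp$.

By convexity and compactness of the unit sphere, that function is therefore at least $\kappa\,d(x,\cdot)$ outside the unit ball, for some $\kappa>0$. By Lemma~\ref{lem:boundary}(2), and since $\varphi(X)$ has finite Hausdorff distance from $Y$, we deduce
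\[
B^I_x(z)\geq\kappa\,d(z,\varphi(x))-C,
\]
where $\kappa$ and $C$ can be chosen independent of $x$ and $I$. The first two assertions follow. The third one is the first variation formula for the convex function $B^I_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(1)]
Let $o$ minimise $B_x^{\{v,w\}}$. Apply Theorem~\ref{thm:B} to the maps $F_1(k)=R_o(kv)$ and $F_2(k)=R_o(kw)$, with values in $T_oY$. By~\eqref{eq:balanced}, the minimum in that theorem is attained at the apex and equals $2$. Hence the mean of $\la R_o(kv),R_o(kw)\ra$ is at most $\la v,w\ra$.

In view of~\eqref{eq:angles} and of the continuity of $R_o$, the angle at $o$ between the two rays equals $\angle(v,w)$ for every $k$. This is also the angular distance between their endpoints, so the rays bound a flat sector~\cite[II.9.9]{BH}.
\end{proof}

From now on, $Y$ is Hilbertian and $I$ is the set of all vertices. A minimiser of $B^I_x$ is called a \emph{barycentre for $x$}. We extend $R_o$ to $\fp$ by positive homogeneity.

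\begin{prop}\label{prop:flat}
Let $o$ be a barycentre for $x$. Then $\int_KR_o(k\omega_i)\,dk=0$ for each $i$, and the restriction of $R_o$ to each maximal abelian subspace of $\fp$ is a linear isometry.
\end{prop}

\begin{proof}
View $T_oY$ as a closed convex cone in a Hilbert space $H$, and let $K$ act on $L^2(K,H)$ by right translations. Set $R_i(k)=R_o(k\omega_i)$ and let $m_i\in T_oY$ be the mean of $R_i$. Taking $\nu=\sum_im_i$ in~\eqref{eq:balanced}, we find $\sum_im_i=0$.

The function $z_i=R_i-m_i$ is fixed by $K_{\omega_i}$, is orthogonal to the constants, and satisfies $|z_i|^2=1-|m_i|^2$. By~\eqref{eq:angles} and~\eqref{eq:linear},
\[
c_{ij}\ \leq\ \la R_i,R_j\ra\ =\ \la m_i,m_j\ra+\la z_i,z_j\ra\ \leq\ \la m_i,m_j\ra+c_{ij}-\frac{c_{ij}}2\big(|m_i|^2+|m_j|^2\big).
\]
Sum over all $i,j$. Since $c_{ij}\geq0$ and $c_{ii}=1$, we conclude that every $m_i$ vanishes and that all these inequalities are equalities.

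For $k\in K$, let $L_k\colon\fa\to H$ be the linear map with $L_k(\omega_i)=R_o(k\omega_i)$. Equality in the first inequality shows, by continuity, that each $L_k$ is an isometry. Equality in the second one allows us to apply Proposition~\ref{prop:linear}. It gives
\[
R_o(kn\omega_i)=L_k(n\omega_i)\qquad(n\in N_K(\fa))
\]
for almost every $k$, and hence for every $k$.

Now let $u\in\fa$ be any unit vector. By~\eqref{eq:angles}, we have $\la R_o(ku),L_k(u')\ra\geq\la u,u'\ra$ for all $u'\in W\omega_1$. The vectors of $W\omega_1$ sum to zero, so all these inequalities are equalities. They also span $\fa$, so the orthogonal projection of $R_o(ku)$ on $L_k(\fa)$ is $L_k(u)$. As both are unit vectors, $R_o(ku)=L_k(u)$. Finally, every maximal abelian subspace of $\fp$ is of the form $k\fa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}(2)]
Let $o$ be a barycentre for $x$ and let $A$ be a maximal flat through $x$. By Proposition~\ref{prop:flat}, the angle at $o$ between any two points of $\Xi(\partial A)$ equals their angular distance. Any two of the corresponding rays therefore bound a flat sector or form a line. Thus the union of all these rays is isometric to $A$.
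\end{proof}

\subsection{Spaces without slabs}
The end of the next proof is the classical argument with three families of walls; compare~\cite{KL1}.

\begin{proof}[Proof of Theorem~\ref{thm:C}(3)]
Choose a barycentre $f(y)$ for each $y\in X$. Any two points of $X$ lie in a maximal flat, so it suffices to show that $f$ is isometric on each maximal flat $A$.

Two distinct flats of $Y$ with boundary $\Xi(\partial A)$ would be parallel and would bound a slab~\cite[II.2.12]{BH}. Hence there is exactly one such flat $Y_A$, and it contains $f(A)$ by point~(2). Identify both $A$ and $Y_A$ with $\fa$, compatibly with $\Xi$. Then $f$ becomes a map $g\colon\fa\to\fa$. By Lemmas~\ref{lem:boundary}(2) and~\ref{lem:bary}, the map $g-\mathrm{Id}$ is bounded.

We claim that if $\alpha$ is a root and $\alpha(y)=\alpha(y')$, then $\alpha(g(y))=\alpha(g(y'))$. Take $y$ as the base point of $X$ and set $o=f(y)$. Let $\fp_\alpha$ be the orthogonal complement of $\ker\alpha$ in the centraliser of $\ker\alpha$ in $\fp$; it has dimension at least two. For each unit vector $u\in\fp_\alpha$, the subspace $\ker\alpha\oplus\R u$ is tangent to a maximal flat $A_u$ which contains both $y$ and $y'$. Thus $Y_{A_u}$ contains both $o$ and $f(y')$, and
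\[
\log_of(y')\ \in\ R_o(\ker\alpha)\oplus\R\,R_o(u).
\]
This sum is orthogonal. Let $e$ be the component of $\log_of(y')$ orthogonal to $R_o(\ker\alpha)$. If $e\neq0$, then $R_o(u)=\pm e/|e|$ for all $u$. This is impossible, since $R_o$ is continuous and odd on the unit sphere of $\fp_\alpha$, which is connected. So $e=0$, which proves the claim.

We can therefore write $\alpha(g(y)-y)=h_\alpha(\alpha(y))$ with $h_\alpha\colon\R\to\R$ bounded. For each simple root $\alpha$, there is another simple root $\beta$ such that $\alpha+\beta$ is a root. Then
\[
h_{\alpha+\beta}(s+s')=h_\alpha(s)+h_\beta(s')\qquad(\forall\,s,s'\in\R).
\]
It follows that $h_\alpha-h_\alpha(0)$ is additive. Being bounded, it vanishes. Hence $g$ is a translation.
\end{proof}

\subsection{Symmetric ambient spaces}
We now assume that $Y$ is a closed convex subset of a symmetric Hadamard manifold $M$. We denote by $\sigma_o$ the geodesic symmetry at a point $o$ of $M$ or of $X$. For $x\in X$, define
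\[
N_x=\{o\in M:\ \sigma_o\circ\Xi=\Xi\circ\sigma_x\}.
\]
Thus $o\in N_x$ if and only if, for every $\xi\in\partial X$, the point $o$ lies on a line joining $\Xi(\xi)$ and $\Xi(\sigma_x\xi)$. As an intersection of parallel sets, $N_x$ is closed and convex~\cite[II.2.14]{BH}. By Proposition~\ref{prop:flat}, it contains every barycentre for $x$.

Since $\sigma_{\sigma_oo'}=\sigma_o\sigma_{o'}\sigma_o$, we have
\begin{equation}\label{eq:reflect}
\sigma_o(N_y)=N_{\sigma_xy}\qquad(o\in N_x,\ y\in X).
\end{equation}
Taking $y=x$, we see that $N_x$ contains the entire line through any two of its points.

\begin{lemma}\label{lem:constant}
For every $\xi\in\partial X$, the function $b_\xi$ is constant on $N_x$.
\end{lemma}

\begin{proof}
The sum $b_\xi+b_{\sigma_x\xi}$ takes its minimal value at every point of $N_x$. Hence $b_\xi$ is affine on $N_x$. Let $q$ be a barycentre for $x$, and consider a line in $N_x$ through $q$, with unit tangent vector $e$. The slope of $b_\xi$ on this line is
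\[
s(\xi)=-\la R_q(\xi),e\ra .
\]
If $\xi$ and $\eta$ are the endpoints of a geodesic of $X$, then $b_\xi+b_\eta$ is bounded below on $M$, by Lemma~\ref{lem:boundary}(3) applied to $\varphi\colon X\to M$. Therefore $s(\xi)+s(\eta)=0$.

For a given $\xi$, the points $\eta$ joined to $\xi$ by a geodesic form a dense subset of the $K$-orbit of $\sigma_x\xi$, namely the open Bruhat cell. By continuity, $s$ is constant on that orbit. Thus $s$ is constant on each $K$-orbit. By Proposition~\ref{prop:flat}, it vanishes on the orbits of the vertices, and then everywhere by linearity on flats.
\end{proof}

\begin{lemma}\label{lem:distance}
Let $x\neq y$ be points of $X$ and let $o\in N_x$. The distance from $o$ to $N_y$ is $d(x,y)$. Moreover, the projection of $o$ on $N_y$ lies on the ray from $o$ to $\Xi(\xi)$, where $\xi$ is the endpoint of the ray from $x$ through $y$.
\end{lemma}

\begin{proof}
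Let $o'\in N_x$ and let $m\in N_x$ be the midpoint of $o$ and $o'$. The isometry $\sigma_m\sigma_o$ maps $o$ to $o'$, and it preserves $N_y$ by~\eqref{eq:reflect}. Hence the distance to $N_y$ is constant on $N_x$. Its value is thus the distance $\rho(x,y)$ between the two sets.

Define points $y_n\in X$ and $o_n\in M$ as follows. Set $y_0=x$, $y_1=y$ and $o_0=o$, let $o_1$ be the projection of $o$ on $N_y$, and put
\[
y_{n+1}=\sigma_{y_n}y_{n-1},\qquad o_{n+1}=\sigma_{o_n}o_{n-1}.
\]
Both sequences are evenly spaced along geodesics. By~\eqref{eq:reflect} and induction, $o_n\in N_{y_n}$ and
\[
\rho(y_{n-1},y_n)=\rho(x,y)=d(o_{n-1},o_n).
\]
So $o_n$ is the projection of $o_{n-1}$ on $N_{y_n}$. It is then also the projection of $o$, because $o_{n-1}$ lies on $[o,o_n]$. Consequently,
\[
\rho(x,y_n)=n\,\rho(x,y).
\]

Let $q_n\in N_{y_n}$ be a barycentre for $y_n$. It lies within $D'$ of $\varphi(y_n)$, so that $\rho(x,y_n)\leq n\,d(x,y)+O(1)$. On the other hand, Lemmas~\ref{lem:constant} and~\ref{lem:boundary}(2) give
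\[
\rho(x,y_n)\ \geq\ b_\xi(o)-b_\xi(o_n)\ =\ b_\xi(q_0)-b_\xi(q_n)\ =\ n\,d(x,y)+O(1).
\]
Letting $n\to\infty$, we obtain $\rho(x,y)=d(x,y)$.

The last display also shows that the convex $1$-Lipschitz function $b_\xi$ has asymptotic slope $-1$ on the ray through the points $o_n$. Its slope is therefore $-1$ throughout, and this ray is the one from $o$ to $\Xi(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix $x\in X$ and a barycentre $q\in Y$ for $x$. Let $P_y$ be the projection on $N_y$, and define $f(y)=P_y(q)$. By Lemma~\ref{lem:distance}, the point $f(y)$ lies on a ray from $q$ to a point of $\partial Y$. Hence $f(y)\in Y$.

We claim that $P_{y'}(f(y))=f(y')$ for all $y,y'$. Suppose that these two points of $N_{y'}$ are distinct, and let $\zeta$ be an endpoint of the line $\ell\se N_{y'}$ through them. All the sets $N_z$ are at finite Hausdorff distance from each other, so $\zeta\in\partial N_z$ for every $z\in X$.

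Let $p\in N_z$ and $p'=P_{z'}(p)$. By Lemma~\ref{lem:distance}, we also have $p=P_z(p')$. If $p\neq p'$, the segment $[p,p']$ thus makes an angle of at least $\pi/2$ with the ray to $\zeta$, at each of its two ends. By convexity, the Busemann function $h$ of $\zeta$ satisfies $h(p)=h(p')$. Applying this three times, we get
\[
h\big(P_{y'}f(y)\big)=h(f(y))=h(q)=h(f(y')).
\]
This is a contradiction, since $h$ is injective on $\ell$. The claim is proved.

By the claim and Lemma~\ref{lem:distance}, we have $d(f(y),f(y'))=d(y,y')$. So $f$ is an isometric embedding of the rescaled space $X$, and its image is a totally geodesic submanifold.

It remains to compare $f$ with $\varphi$. Since $f(y)\in N_y$, the map $R_{f(y)}$ is odd on $T_yX$. The sum of the invariant probability measures on the orbits $K\omega_i$ is preserved by $u\mapsto-u$. Hence~\eqref{eq:balanced} holds at $f(y)$, and $f(y)$ is a barycentre for $y$. By Lemma~\ref{lem:bary}, it lies within $D'$ of $\varphi(y)$. Therefore $f(X)$ has finite Hausdorff distance from $Y$.
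\end{proof}

\section{Further results}\label{sec:further}

\subsection{Bruhat--Tits buildings}
Over a non-Archimedean field, the analogue of~\eqref{eq:linear} is a strict inequality. This rules out roughly similar embeddings altogether. The estimate below is of the kind used by Lafforgue~\cite{La}.

Let $\cO$ be the ring of integers of $\mathbf k$, with residue field $\F_q$. In this subsection, $K=\SL_3(\cO)$. Let $K_1$ and $K_2$ be the stabilisers in $K$ of an incident point and line of the projective plane over $\mathbf k$. Set
\[
\theta=\frac{\sqrt q}{q+1}<\frac12 .
\]

\begin{lemma}\label{lem:padic}
Consider a continuous unitary representation of $K$ without non-zero invariant vectors. If $z_i$ is fixed by $K_i$ for $i=1,2$, then $|\la z_1,z_2\ra|\leq\theta\,|z_1|\,|z_2|$.
\end{lemma}

\begin{proof}
Let $K(n)$ be the $n$-th congruence subgroup, with $K(0)=K$. After an orthogonal decomposition, we can assume that for some $n\geq0$ the group $K(n+1)$ acts trivially and $K(n)$ has no non-zero invariant vector.

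If $n=0$, the representation factors through $\SL_3(\F_q)$. The bound is then the second singular value of the normalised incidence matrix of the projective plane over $\F_q$, which is $\theta$.

If $n\geq1$, decompose the representation under the abelian group $K(n)/K(n+1)\cong\mathfrak{sl}_3(\F_q)$. The vector $z_i$ is supported on the non-trivial characters that vanish on a maximal parabolic subalgebra. There are $q^2-1$ of them and $K_i$ permutes them transitively, so the corresponding components of $z_i$ have equal norms. The two sets of characters have $q-1$ elements in common. Hence $|\la z_1,z_2\ra|\leq|z_1|\,|z_2|/(q+1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:D}]
The building of $\SL_n(\mathbf k)$ contains a convex copy of that of $\SL_3(\mathbf k)$, so we can assume $n=3$. Suppose that $\varphi$ is a roughly similar embedding in a complete Hilbertian CAT(0) space $Y$, and rescale so that $t=1$. Let $x$ be the vertex fixed by $K$, and let $\xi_1,\xi_2$ be the adjacent vertices at infinity fixed by $K_1,K_2$. Consider the function
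\[
B=\int_K(b_{k\xi_1}+b_{k\xi_2})\,dk
\]
on $Y$, where the Busemann functions vanish at $\varphi(x)$. Some $K$-translate of $\xi_2$ is joined to $\xi_1$ by a line through $x$. By Lemma~\ref{lem:boundary}(3), it follows that $B\geq-3D$.

Let $o\in Y$, and let $m_i\in T_oY$ be the mean of $k\mapsto R_o(k\xi_i)$. Since $\angle(\xi_1,\xi_2)=\pi/3$, Lemma~\ref{lem:padic} gives
\[
\frac12\ \leq\ \int_K\la R_o(k\xi_1),R_o(k\xi_2)\ra\,dk\ \leq\ \la m_1,m_2\ra+\theta\ \leq\ \frac14|m_1+m_2|^2+\theta .
\]
Thus $|m_1+m_2|\geq\kappa$ at every point $o$, where $\kappa=2\sqrt{1/2-\theta}>0$.

On the other hand, $B$ is continuous and bounded below. Ekeland's variational principle~\cite{Ek} provides a point $o$ such that $B(z)\geq B(o)-\frac\kappa2\,d(o,z)$ for all $z$. At this point, $\la m_1+m_2,\nu\ra\leq\frac\kappa2|\nu|$ for all $\nu\in T_oY$. Taking $\nu=m_1+m_2$ gives a contradiction.
\end{proof}

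\subsection{On the hypotheses}
The two examples below show that Theorem~\ref{thm:A} has no immediate extension to embeddings with non-convex image, nor to boundary maps alone.

\begin{exam}
The map $y\mapsto\big(y,\sqrt{d(x,y)}\big)$ is a roughly similar embedding of $X$ in $X\times\R$, with $t=1$ and $D=1/2$. The totally geodesic copies of $X$ in $X\times\R$ are the horizontal slices, and the map is at infinite distance from all of them.
\end{exam}

\begin{exam}
Let $0<\vartheta<\pi/4$. The map $u\mapsto(\cos\vartheta\cdot u,\ \sin\vartheta\cdot u)$ from $\partial X$ to $\partial(X\times X)$ is continuous and preserves angular distances. The conclusion of Proposition~\ref{prop:flat} holds for it at each point $(x,x)$. However, its image does not bound a totally geodesic copy of $X$. Indeed, if both projections of such a copy are non-constant, then they are homotheties onto $X$ with the same ratio. This is why Lemma~\ref{lem:distance} uses the rough similarity itself.
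\end{exam}

We close with the two questions that our arguments leave open.

\begin{prob}
Does every complete CAT(0) space roughly similar to $X$ contain a convex homothetic copy of $X$?
\end{prob}

A positive answer along our lines requires two further steps. One is to extend Proposition~\ref{prop:linear} to equality cases of Theorem~\ref{thm:B} in singular cones. The other is to remove the assumption on slabs from Theorem~\ref{thm:C}(3).

\begin{prob}
Does Theorem~\ref{thm:B} hold for finite spherical buildings?
\end{prob}

Our proof uses that the energy $E$ is $K$-invariant and yet splits along the root spaces of every apartment. We do not know a substitute for this property over a finite field.

\begin{thebibliography}{99}

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

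\bibitem{BS} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CM} P.-E. Caprace and N.~Monod, \emph{Isometry groups of non-positively curved spaces: structure theory}, J. Topol. 2 (2009).

\bibitem{DE} A.~Douady and C.~J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem{Du1} B.~Duchesne, \emph{Infinite dimensional Riemannian symmetric spaces with fixed-sign curvature operator}, Ann. Inst. Fourier 65 (2015).

\bibitem{Du2} B.~Duchesne, \emph{Superrigidity in infinite dimension and finite rank via harmonic maps}, Groups Geom. Dyn. 9 (2015).

\bibitem{DS} B.~Duchesne and C.-L. Simon, \emph{The variety of group actions on all algebraic real hyperbolic spaces}, arXiv:2603.03863.

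\bibitem{Ek} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).

\bibitem{Gr} M.~Gromov, \emph{CAT($\kappa$)-spaces: construction and concentration}, Zap. Nauchn. Sem. POMI 280 (2001).

\bibitem{IN} H.~Izeki and S.~Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005).

\bibitem{Ka} F.~I. Karpelevich, \emph{Surfaces of transitivity of a semisimple subgroup of the group of motions of a symmetric space}, Dokl. Akad. Nauk SSSR 93 (1953).

\bibitem{KL1} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).

\bibitem{KL2} B.~Kleiner and B.~Leeb, \emph{Rigidity of invariant convex sets in symmetric spaces}, Invent. Math. 163 (2006).

\bibitem{KS} N.~Korevaar and R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).

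\bibitem{La} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).

\bibitem{Le} B.~Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften 326 (2000).

\bibitem{Ma} U.~F. Mayer, \emph{Gradient flows on nonpositively curved metric spaces and harmonic maps}, Comm. Anal. Geom. 6 (1998).

\bibitem{MSY} N.~Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. 113 (1993).

\bibitem{MP} N.~Monod and P.~Py, \emph{An exotic deformation of the hyperbolic space}, Amer. J. Math. 136 (2014).

\bibitem{Mo} G.~D. Mostow, \emph{Some new decomposition theorems for semi-simple groups}, Mem. Amer. Math. Soc. 14 (1955).

\bibitem{Pa} P.~Pansu, \emph{Superrigidit\'e g\'eom\'etrique et applications harmoniques}, S\'emin. Congr. 18, Soc. Math. France, 2009.

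\bibitem{Q} J.-F. Quint, \emph{Groupes convexes cocompacts en rang sup\'erieur}, Geom. Dedicata 113 (2005).

\bibitem{St} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\bibitem{Wa} M.-T. Wang, \emph{Generalized harmonic maps and representations of discrete groups}, Comm. Anal. Geom. 8 (2000).

\end{thebibliography}

\end{document}
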